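# Uniqueness in law for diffusions with measurable triangular coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the martingale problem for a uniformly elliptic diffusion in $\mathbb R^n$ with bounded measurable coefficients is well-posed whenever each entry $A_{ij}$ of the diffusion matrix depends only on time and on the first $\max(i,j)$ coordinates. No continuity or smallness is assumed, the dimension is arbitrary, and the statement becomes false if $\max(i,j)$ is replaced by $\max(i,j)+1$. More generally, uniqueness in law is preserved when a scalar diffusion with measurable coefficients is attached, with any nondegenerate correlation, to a well-posed and possibly non-Markovian system. The proof rests on a Cordes condition for backward stochastic partial differential equations, which reduces to ellipticity in one space dimension. The same condition yields strong solutions of stochastic Isaacs equations with measurable coefficients, and saddle points for the associated games.

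## 1 Introduction

We study uniqueness in law for systems of stochastic differential equations of the form

$$
dZ^i_t=B^i(t,Z_t)\,dt+\sum_{l}\Sigma^{il}(t,Z^1_t,\dots,Z^i_t)\,d\widetilde W^l_t,\qquad 1\le i\le n,\tag{1.1}
$$

where $\widetilde W$ is a Brownian motion, the coefficients are bounded and Borel measurable, and $A:=\frac12\Sigma\Sigma^\top$ is uniformly positive definite. Equivalently, we study the martingale problem for the operator $A:D^2+B\cdot\nabla$ under the hypothesis

$$
A_{ij}=A_{ij}(t,z_1,\dots,z_{\max(i,j)}).\tag{1.2}
$$

We call such coefficients *triangular*. They occur whenever one process drives the volatility of another, as for an asset price and its stochastic volatility factors. They also describe particles in a common random velocity field, where $A_{ij}$ depends only on $(t,z_i,z_j)$.

Deciding which discontinuous coefficients determine a unique diffusion is a classical problem. Solutions always exist [14]. They are unique if $A$ is continuous, if $n=1$, or if $n=2$ and $A$ is independent of time [13, 29]. Nadirashvili [22] showed that uniqueness can fail for $n\ge3$; see also [27]. Further positive results concern coefficients close to a constant matrix, piecewise constant coefficients [1], and special sets of discontinuities [15, 16].

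The closest earlier results known to us come from Sobolev estimates for partially regular coefficients. Dong and Krylov [6] allow coefficients that are measurable in two variables and have small mean oscillation in the others. Dong [5] treats hierarchical coefficients where, roughly speaking, $A_{ij}$ is measurable in time and in the first $\max(i,j)-1$ coordinates, and has small mean oscillation in the rest. Under (1.2), the regularity in the coordinate $z_{\max(i,j)}$ is lost, and $W^{2,p}$ estimates with $p>3$ fail already for $n=1$ [18]. If $A$ is diagonal, one can condition on the paths of the earlier coordinates and use the one-dimensional theorem. This argument is unavailable for correlated coordinates. To our knowledge, uniqueness under (1.2) was open even for $n=2$.

We settle this question in every dimension, using an idea of Smears and Süli [28] from the analysis of parabolic Hamilton–Jacobi–Bellman equations. Building on the work of Cordes [4] and Campanato [3], they multiply the whole equation, including its time derivative, by a scalar function that brings it close to a heat operator. They then control the difference through an energy identity in the Gelfand triple $H^2\subset H^1\subset L^2$.

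We regard the first $k-1$ coordinates as a random environment for the $k$-th. The backward Kolmogorov equation then becomes a backward stochastic partial differential equation, in which the correlation contributes an additional term of top order. The Itô correction in the energy identity controls precisely this term. The resulting Cordes condition is equivalent to ellipticity for a scalar coordinate, so the coordinates can be added one at a time.

Strong solutions of linear backward equations in nondivergence form were obtained in [7, 8] for uniformly continuous leading coefficients. The fully nonlinear equations were introduced by Peng [23], and their viscosity solutions are studied in [24, 25] for control problems and in [26] for games. Our argument needs neither continuity in space nor convexity of the nonlinearity, so we give it directly for Isaacs equations.

The paper is organised as follows. Section 2 introduces the Cordes condition and solves the backward equation. Section 3 derives a bound on occupation measures. The main results on uniqueness in law are Theorems 6, 7 and 8 of section 4. Section 5 shows that the triangular hypothesis cannot be relaxed by one coordinate, and section 6 gives an application to games.

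## 2 Analysis of the problem

Fix $T>0$. An *environment* is a filtered probability space $(\Omega,\mathcal F_T,(\mathcal F_t),P)$ satisfying the usual conditions, together with an $m$-dimensional Brownian motion $W$, such that every square-integrable martingale has the form

$$
N_t=N_0+\int_0^t\theta_s\cdot dW_s.\tag{2.1}
$$

We allow $m=0$, and $\mathcal F_0$ need not be trivial. It matters below that the filtration may be larger than the one generated by $W$. Let $\mathcal P$ be the predictable $\sigma$-algebra. A function of $(\omega,t,x)$ is called *predictable* if it is $\mathcal P\otimes\mathcal B(\mathbb R^d)$-measurable.

Let $a$, $\sigma$ and $b$ be predictable functions with values in the symmetric $d\times d$ matrices, in $\mathbb R^{d\times m}$ and in $\mathbb R^d$. We assume that there are positive constants $K$ and $\nu$ such that

$$
|a|,\ |\sigma|,\ |b|\le K,\qquad 2a-\sigma\sigma^\top\ge\nu\,\mathrm{Id},\tag{2.2}
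$$

where $|\cdot|$ is the Frobenius norm.

An *extension* of the environment is a filtered probability space $(\bar\Omega,(\mathcal G_t),\bar P)$ with a measure-preserving map to $\Omega$ that pulls $\mathcal F_t$ back into $\mathcal G_t$, such that $W$ is a $(\mathcal G_t)$-Brownian motion. A continuous adapted process $X$ on an extension has *characteristics* $(\mathsf a,\mathsf s,\mathsf b)$ if $M:=X-X_0-\int_0^\cdot\mathsf b\,dt$ is a martingale with

$$
d\langle M\rangle_t=2\mathsf a_t\,dt,\qquad d\langle M,W\rangle_t=\mathsf s_t\,dt .
$$

We call $X$ a *solution* if its characteristics are $(a,\sigma,b)(t,X_t)$. Its *initial law* $\mu_0(\omega,dx)$ is the conditional law of $X_0$ given $\mathcal F_0$. Its *law* is the joint law of $(\omega,X)$.

We will use either of the following hypotheses.

**(C)** There exist $\varepsilon\in(0,1]$ and a predictable process $\kappa=\kappa(\omega,t)$, with values in a compact subset of $(0,\infty)$, such that

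$$
\frac{|a|^2+\kappa|\sigma|^2+\kappa^2}{(\operatorname{Tr}a+\kappa)^2}\le\frac1{d+\varepsilon}.\tag{2.3}
$$

**(U)** The functions $a$ and $\sigma$ are uniformly continuous in $x$, uniformly in $(\omega,t)$. In this case we set $\kappa:=1$.

For $\sigma=0$ and constant $\kappa$, (2.3) is the parabolic Cordes condition of [28]. For $d=1$ and $\kappa=1$, it reads

$$
\varepsilon\,(a^2+|\sigma|^2+1)\le 2a-|\sigma|^2 .
$$

Hence **(C) follows from (2.2) when $d=1$.**

Let $\mathcal C=\mathcal C(\omega,t)$ be the set of triples that satisfy (2.2) and (2.3). It is closed and convex, because $\sigma\mapsto\sigma\sigma^\top$ is convex and (2.3) bounds the Euclidean norm of $(a,\sqrt\kappa\,\sigma,\kappa)$ by an affine function. After increasing $K$ and decreasing $\nu$, we may assume that $(\kappa\,\mathrm{Id},0,0)$ satisfies (2.2). This triple also satisfies (2.3).

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\mathbb R^d)$. Let $\mathbb L$ be the space of predictable functions that are square-integrable for $dP\,dt\,dx$. Let $\mathcal H$ be the space of predictable $u\in L^2(\Omega\times(0,T);H^2)$ of the form

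$$
u(t)=u(0)+\int_0^t\dot u\,ds+\int_0^t\psi_u\cdot dW_s,
$$

where $u(0)\in L^2(\Omega,\mathcal F_0;H^1)$, and where $\dot u$, $\psi_u$ and $\nabla\psi_u$ have components in $\mathbb L$. As in [24], we treat the drift $\dot u$ and the integrand $\psi_u$ as linear operators acting on $u$. Define

$$
Lu:=a:D^2u+\sigma:\nabla\psi_u+b\cdot\nabla u,\qquad L_\kappa u:=\kappa^{-1}\dot u+\Delta u,
$$

where $\sigma:\nabla\psi:=\sum_{i,l}\sigma_{il}\partial_i\psi_l$, and define pointwise

$$
[u]^2:=\kappa^{-2}|\dot u|^2+|D^2u|^2+\kappa^{-1}|\nabla\psi_u|^2 .
$$

Under (C), the renormalisation factor

$$
\gamma:=\frac{\operatorname{Tr}a+\kappa}{|a|^2+\kappa|\sigma|^2+\kappa^2}
$$

lies between two positive constants $\gamma_0$ and $\gamma_1$.

**Lemma 1.** *Suppose that (2.2) and (C) hold. Then, for every $u\in\mathcal H$, we have almost everywhere*

$$
\bigl|\gamma\,(\dot u+a:D^2u+\sigma:\nabla\psi_u)-L_\kappa u\bigr|\le\sqrt{1-\varepsilon}\;[u].
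$$

*Proof.* The expression inside the absolute value equals

$$
(\gamma\kappa-1)\,\kappa^{-1}\dot u+(\gamma a-\mathrm{Id}):D^2u+\gamma\kappa^{1/2}\sigma:\kappa^{-1/2}\nabla\psi_u .
$$

By (2.3), its coefficients satisfy

$$
(\gamma\kappa-1)^2+|\gamma a-\mathrm{Id}|^2+\gamma^2\kappa|\sigma|^2=d+1-\frac{(\operatorname{Tr}a+\kappa)^2}{|a|^2+\kappa|\sigma|^2+\kappa^2}\le1-\varepsilon .
$$

The Cauchy–Schwarz Inequality gives the result. ∎

The notation $\lesssim$ hides constants that depend only on $d$, $m$, $T$, $K$, $\nu$, $\varepsilon$, the bounds on $\kappa$, and the modulus of continuity in (U).

### 2.1 The backward equation

Itô's formula for the square of the norm [19], applied in the triple $H^2\subset H^1\subset L^2$, shows that each $u\in\mathcal H$ has continuous paths in $H^1$. It also gives, for every $\lambda\ge1$,

$$
E\|u(0)\|^2+E\!\int_0^T\!e^{\lambda t}\bigl(\lambda\|u\|^2+\|\psi_u\|^2\bigr)dt=e^{\lambda T}E\|u(T)\|^2-2E\!\int_0^T\!e^{\lambda t}\langle\dot u,u\rangle\,dt,\tag{2.4}
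$$

$$
E\|\nabla u(0)\|^2+E\!\int_0^T\!e^{\lambda t}\bigl(\lambda\|\nabla u\|^2+\|\nabla\psi_u\|^2\bigr)dt=e^{\lambda T}E\|\nabla u(T)\|^2+2E\!\int_0^T\!e^{\lambda t}\langle\dot u,\Delta u\rangle\,dt.\tag{2.5}
$$

Let $\mathcal H_0:=\{u\in\mathcal H:u(T)=0\}$, and set

$$
\|h\|_\lambda^2:=E\int_0^T\kappa\,e^{\lambda t}\|h\|^2\,dt,\qquad |||u|||_\lambda:=\|\,[u]\,\|_\lambda .
$$

**Lemma 2.** *For every $\lambda\ge1$ and $u\in\mathcal H_0$, we have*

$$
|||u|||_\lambda\le\|L_\kappa u\|_\lambda,\tag{2.6}
$$

$$
\|u\|_\lambda+\|\nabla u\|_\lambda+\|\psi_u\|_\lambda\lesssim\lambda^{-1/2}|||u|||_\lambda,\qquad E\|u(0)\|_{H^1}^2\lesssim|||u|||_\lambda^2.\tag{2.7}
$$

*Moreover, for each $h\in\mathbb L$ and $g\in L^2(\Omega,\mathcal F_T;H^1)$, there is a unique $u\in\mathcal H$ with $L_\kappa u=h$ and $u(T)=g$.*

*Proof.* Since $\|\Delta u\|=\|D^2u\|$, we have

$$
\|L_\kappa u\|_\lambda^2=\|\kappa^{-1}\dot u\|_\lambda^2+\|D^2u\|_\lambda^2+2E\int_0^Te^{\lambda t}\langle\dot u,\Delta u\rangle\,dt .
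$$

By (2.5), the last term is at least $\|\kappa^{-1/2}\nabla\psi_u\|_\lambda^2$. This proves (2.6).

The identity (2.4) first gives $\|u\|_\lambda\lesssim\lambda^{-1}\|\dot u\|_\lambda$, and then $E\|u(0)\|^2+\|\psi_u\|_\lambda^2\lesssim\lambda^{-1}\|\dot u\|_\lambda^2$. The right-hand side of (2.5) is $\lesssim|||u|||_\lambda^2$. These bounds prove (2.7).

For general $u\in\mathcal H$, the same computation bounds all the norms in the definition of $\mathcal H$ in terms of $\|L_\kappa u\|_{\mathbb L}$ and $\|u(T)\|_{L^2(\Omega;H^1)}$. This gives uniqueness. By density, it also reduces existence to data whose Fourier transforms in $x$ are supported in a fixed ball. The Laplacian is bounded on the corresponding closed subspace of $L^2(\mathbb R^d)$. On that subspace,

$$
du=\kappa(h-\Delta u)\,dt+\psi\cdot dW,\qquad u(T)=g,
$$

is a backward stochastic differential equation with a Lipschitz driver. It is solved by (2.1) and Picard iteration. ∎

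Let $\Lambda_1$ and $\Lambda_2$ be compact metric spaces. Let $a^{\alpha\beta}$, $\sigma^{\alpha\beta}$, $b^{\alpha\beta}$ and $f^{\alpha\beta}$ be predictable, and continuous in $(\alpha,\beta)\in\Lambda_1\times\Lambda_2$. Write $L^{\alpha\beta}$ for the corresponding operators. The stochastic Isaacs equation is

$$
\dot u+\inf_{\alpha}\sup_{\beta}\bigl[L^{\alpha\beta}u+f^{\alpha\beta}\bigr]=0\quad\text{a.e.},\qquad u(T)=g.\tag{2.8}
$$

The following proof adapts the well-posedness argument of [28]. Its extension to deterministic elliptic Isaacs equations is due to Kawecki and Smears [12].

**Theorem 3.** *Suppose that all the triples $(a^{\alpha\beta},\sigma^{\alpha\beta},b^{\alpha\beta})$ take values in $\mathcal C$, that $\bar f:=\sup_{\alpha,\beta}|f^{\alpha\beta}|\in\mathbb L$, and that $g\in L^2(\Omega,\mathcal F_T;H^1)$. Then (2.8) has a unique solution $u\in\mathcal H$. If $g=0$, then $|||u|||_1\lesssim\|\bar f\|_{\mathbb L}$.*

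*Proof.* Define

$$
F_\gamma[u]:=\inf_\alpha\sup_\beta\bigl[\gamma^{\alpha\beta}(\dot u+L^{\alpha\beta}u+f^{\alpha\beta})\bigr]\in\mathbb L .
$$

For real $s$, the number $\gamma^{\alpha\beta}s$ lies between $\min(\gamma_0s,\gamma_1s)$ and $\max(\gamma_0s,\gamma_1s)$. These two functions of $s$ are continuous and increasing, so they commute with infima and suprema, and both have the sign of $s$. Hence the equation in (2.8) is equivalent to $F_\gamma[u]=0$.

For $h\in\mathbb L$, let $Sh$ be the solution given by Lemma 2, and set $\Phi(h):=h-F_\gamma[Sh]$. Solutions of (2.8) correspond bijectively to fixed points of $\Phi$. For $w:=Sh_1-Sh_2\in\mathcal H_0$, Lemma 1 gives

$$
|\Phi(h_1)-\Phi(h_2)|\le\sqrt{1-\varepsilon}\,[w]+\gamma_1K|\nabla w| .
$$

It follows from (2.6) and (2.7) that

$$
\|\Phi(h_1)-\Phi(h_2)\|_\lambda\le\bigl(\sqrt{1-\varepsilon}+C\lambda^{-1/2}\bigr)\|h_1-h_2\|_\lambda .
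$$

Thus $\Phi$ is a contraction for a fixed large $\lambda$. If $g=0$, then $|\Phi(0)|\le\gamma_1\bar f$, which bounds the fixed point. The last assertion follows from (2.6) and the equivalence of the weighted norms. ∎

Under (U), we need only linear equations. For Brownian filtrations, the next result is essentially contained in [7, 8]. We include the proof to cover general environments.

**Lemma 4.** *Suppose that (2.2) and (U) hold. There is a $\delta_0>0$ with the following property. Let $\tilde L$ have predictable coefficients with $|\tilde a-a|+|\tilde\sigma-\sigma|\le\delta_0$ and $|\tilde b|\le K$. Then, for each $h\in\mathbb L$, there is a unique $u\in\mathcal H_0$ with $\dot u+\tilde Lu+h=0$, and $|||u|||_1\lesssim\|h\|_{\mathbb L}$.*

*Proof.* Let $\bar a$ and $\bar\sigma$ be the values of $a$ and $\sigma$ at a fixed point of $\mathbb R^d$. For $v\in\mathcal H_0$, put $k:=\dot v+\bar a:D^2v+\bar\sigma:\nabla\psi_v$. Integration by parts gives

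$$
\langle\bar a:D^2v+\bar\sigma:\nabla\psi_v,\Delta v\rangle=\sum_j\Bigl(\langle\bar a\nabla\partial_jv,\nabla\partial_jv\rangle+\langle\partial_j\psi_v,\bar\sigma^\top\nabla\partial_jv\rangle\Bigr).
$$

Together with (2.5) and (2.2), this yields

$$
2E\int_0^Te^{\lambda t}\langle k,\Delta v\rangle\,dt\ge\nu\|D^2v\|_\lambda^2+\sum_j\|\partial_j\psi_v+\bar\sigma^\top\nabla\partial_jv\|_\lambda^2 .
$$

We obtain bounds successively on $D^2v$, $\nabla\psi_v$ and $\dot v$. Hence $|||v|||_\lambda\le C_1\|k\|_\lambda$, with $C_1$ independent of $\lambda$.

Set $\delta_0:=1/(4C_1)$. Choose $r>0$ such that $|a(x)-a(x')|+|\sigma(x)-\sigma(x')|\le\delta_0$ whenever $|x-x'|\le r$. If $v$ is supported in a fixed ball of radius $r$, then freezing the coefficients at its centre gives

$$
|||v|||_\lambda\le2C_1\|\dot v+\tilde a:D^2v+\tilde\sigma:\nabla\psi_v\|_\lambda .
$$

Let $\zeta_j$ be lattice translates of a smooth function supported in such a ball, with $\sum_j\zeta_j^2=1$. Apply the last inequality to $v=\zeta_ju$, square, and sum over $j$. All commutators involve only $u$, $\nabla u$ and $\psi_u$, so

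$$
|||u|||_\lambda\lesssim\|\dot u+\tilde Lu\|_\lambda+\|u\|_\lambda+\|\nabla u\|_\lambda+\|\psi_u\|_\lambda .
$$

By (2.7), the last three terms can be absorbed for large $\lambda$. The hypotheses are preserved when both triples of coefficients are moved along the segments joining them to $(\mathrm{Id},0,0)$. Solvability therefore follows from Lemma 2 and the method of continuity. ∎

## 3 Occupation bound

Let $\eta\ge0$ be a smooth even function of unit integral, supported in the unit ball. Put $\eta_\delta:=\delta^{-d}\eta(\cdot/\delta)$ and $u^\delta:=u*\eta_\delta$.

For $u\in\mathcal H$, the fields $u^\delta$, $\dot u^\delta$ and $\psi_u^\delta$ are square-integrable with values in $C^k_b(\mathbb R^d)$ for every $k$. Let $X$ have bounded characteristics $(\mathsf a,\mathsf s,\mathsf b)$. The Itô–Wentzell formula [17] then shows that

$$
u^\delta(t,X_t)-\int_0^t\bigl(\dot u^\delta+\mathsf a_s:D^2u^\delta+\mathsf s_s:\nabla\psi_u^\delta+\mathsf b_s\cdot\nabla u^\delta\bigr)(s,X_s)\,ds\tag{3.1}
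$$

is a $(\mathcal G_t)$-martingale.

To remove the mollification, we need to bound integrals along $X$ by the norm of $\mathbb L$. The usual Krylov estimate does not suffice, because the integrands depend on the environment. We use an averaging of the coefficients that is familiar from proofs of superposition principles [9, 21].

A $\mathcal G_0$-measurable random variable $\xi\in[0,1]$ is called an *admissible weight* if there is a constant $C_\xi$ such that

$$
\bar E\bigl[\xi\,|v(X_0)|\bigr]\le C_\xi\bigl(E\|v\|_{H^1}^2\bigr)^{1/2}\tag{3.2}
$$

for all $v\in L^2(\Omega,\mathcal F_0;H^1)$ that are continuous in $x$. If $d=1$, then $\xi=1$ is admissible by the Sobolev embedding. If $\mu_0=q(\omega,x)\,dx$, then the indicators $\xi_j$ of the events $\{q(X_0)\le j\}$ are admissible with $C_{\xi_j}=\sqrt j$, and they increase to $1$.

**Theorem 5.** *Suppose either that the characteristics of $X$ take values in $\mathcal C$, or that (2.2) and (U) hold and $X$ is a solution. Let $\xi$ be an admissible weight. Then, for every predictable $h$,*

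$$
\bar E\Bigl[\xi\int_0^T|h(t,X_t)|\,dt\Bigr]\lesssim C_\xi\|h\|_{\mathbb L}.\tag{3.3}
$$

*Proof.* Consider the finite measure

$$
\mathfrak m_\delta:=\xi\,\eta_\delta(x-X_t)\,d\bar P\,dt\,dx .
$$

Its restriction to $\mathcal P\otimes\mathcal B(\mathbb R^d)$ has a density $p_\delta$ with respect to $dP\,dt\,dx$, and $p_\delta\in\mathbb L$ by Jensen's Inequality. On $\{p_\delta>0\}$, let $(\tilde a,\tilde\sigma,\tilde b)$ be the conditional expectation of $(\mathsf a,\mathsf s,\mathsf b)$ given $\mathcal P\otimes\mathcal B(\mathbb R^d)$ under $\mathfrak m_\delta$.

In the first case, this triple takes values in $\mathcal C$, because $\mathcal C$ is convex and $\kappa$ is predictable. We extend it by $(\kappa\,\mathrm{Id},0,0)$ on $\{p_\delta=0\}$. In the second case, $|x-X_t|\le\delta$ holds $\mathfrak m_\delta$-almost everywhere. After extension by $(a,\sigma,b)$, the triple therefore satisfies the hypotheses of Lemma 4 for small $\delta$.

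In either case, Theorem 3 or Lemma 4, together with (2.7), provides $u\in\mathcal H_0$ such that

$$
\dot u+\tilde Lu+p_\delta=0,\qquad E\|u(0)\|_{H^1}^2\lesssim\|p_\delta\|_{\mathbb L}^2 .
$$

Multiply the martingale (3.1) by $\xi$ and take expectations. The definition of the averaged coefficients gives

$$
\begin{aligned}
\bar E\bigl[\xi\,u^\delta(0,X_0)\bigr]&=-\int\bigl(\dot u+\mathsf a:D^2u+\mathsf s:\nabla\psi_u+\mathsf b\cdot\nabla u\bigr)\,d\mathfrak m_\delta\\
&=-E\int_0^T\langle\dot u+\tilde Lu,p_\delta\rangle\,dt=\|p_\delta\|_{\mathbb L}^2 .
\end{aligned}
$$

By (3.2), we obtain $\|p_\delta\|_{\mathbb L}\lesssim C_\xi$.

Let $p$ be a weak limit point of $p_\delta$ as $\delta\to0$. For $h=1_Q\,\phi(x)$, with $Q\in\mathcal P$ and $\phi\in C_c(\mathbb R^d)$, passage to the limit gives

$$
\bar E\Bigl[\xi\int_0^Th(t,X_t)\,dt\Bigr]=E\int_0^T\langle h,p\rangle\,dt .
$$

A monotone class argument extends this identity to all nonnegative predictable $h$, and (3.3) follows. ∎

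## 4 Well-posedness

### 4.1 Diffusions in an environment

The uniqueness proof below is a duality argument, as in [29] for deterministic coefficients and in [2] for filtering equations.

**Theorem 6.** *Let (2.2) hold, and suppose that one of the following is true:*

1. *$d=1$, and $\mu_0$ is arbitrary;*
2. *(C) or (U) holds, and $\mu_0(\omega,\cdot)$ is almost surely absolutely continuous.*

*Then there exists a solution with initial law $\mu_0$, and its law is unique.*

*Proof.* In both cases there are admissible weights $\xi_j\uparrow1$, which are functions of $(\omega,X_0)$ determined by $\mu_0$.

*Uniqueness.* Let $X$ be a solution and let $\xi$ be one of these weights. For $h\in\mathbb L$, let $\mathcal Rh:=u\in\mathcal H_0$ be the solution of $\dot u+Lu+h=0$. The operator $\mathcal R$ depends only on the environment and on the coefficients. As $\delta\to0$, we have

$$
u^\delta\to u,\qquad\dot u^\delta+Lu^\delta\to-h\qquad\text{in }\mathbb L .
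$$

Hence (3.1) and (3.3) imply that

$$
\bar E\Bigl[\xi\int_0^Th(t,X_t)\,dt\Bigr]=\lim_{\delta\to0}\bar E\bigl[\xi\,(\mathcal Rh)^\delta(0,X_0)\bigr].\tag{4.1}
$$

They also imply that, for every bounded $(\mathcal G_t)$-progressive process $\chi$,

$$
\bar E\Bigl[\xi\int_0^T\chi_s\int_s^Th(t,X_t)\,dt\,ds\Bigr]=\bar E\Bigl[\xi\int_0^T\chi_s\,(\mathcal Rh)(s,X_s)\,ds\Bigr].\tag{4.2}
$$

For bounded predictable $h_1,\dots,h_{k-1}$ and $h_k\in\mathbb L$, define

$$
I(h_1,\dots,h_k):=\bar E\Bigl[\xi\int_{0<t_1<\dots<t_k<T}\prod_{i=1}^kh_i(t_i,X_{t_i})\,dt_1\cdots dt_k\Bigr].
$$

The identity (4.2) shows that

$$
I(h_1,\dots,h_k)=I(h_1,\dots,h_{k-2},\,h_{k-1}\mathcal Rh_k).
$$

The right-hand side of (4.1) depends on $X$ only through $\mu_0$. By induction, all the numbers $I(h_1,\dots,h_k)$ are the same for any two solutions with initial law $\mu_0$.

Let $\Gamma$ be bounded and $\mathcal F_T$-measurable, and let $N_t:=E[\Gamma\mid\mathcal F_t]$. By (2.1), $N$ is continuous and remains a martingale in every extension. For bounded Borel functions $\chi_i$ and $\phi_i\in C_c(\mathbb R^d)$, choose

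$$
h_i:=\chi_i(t)\phi_i(x)\quad(i<k),\qquad h_k:=\chi_k(t)\phi_k(x)N_t .
$$

In the resulting expectation, $N_{t_k}$ may be replaced by $\Gamma$. Since the $\chi_i$ are arbitrary, the quantity

$$
\bar E\Bigl[\xi\,\Gamma\prod_{i=1}^k\phi_i(X_{t_i})\Bigr]
$$

is the same for both solutions, for almost all $t_1<\dots<t_k$. By continuity, this holds for all such times. Letting $\xi=\xi_j\uparrow1$ shows that the laws coincide.

*Existence.* Write $c:=(a,\sigma,b)$ and $c_n:=(a_n,\sigma_n,b_n):=c*\eta_{1/n}$. By convexity, $c_n$ satisfies the same hypotheses as $c$, with the same constants. Equip $\Omega_0:=\Omega\times\mathbb R^d$ with the measure $P(d\omega)\mu_0(\omega,dx)$, let $X_0$ be its second coordinate, and adjoin an independent Brownian motion $\widetilde W$. The equation

$$
dX=b_n\,dt+\sigma_n\,dW+(2a_n-\sigma_n\sigma_n^\top)^{1/2}\,d\widetilde W
$$

has Lipschitz coefficients, and hence a solution starting from $X_0$. Let $Q_n$ be its law on $\Omega_0\times C([0,T];\mathbb R^d)$.

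The first marginal of $Q_n$ is fixed, and the second marginals are tight. By [10], a subsequence converges to a probability measure $Q$ against all bounded measurable functions that are continuous in the path. The occupation densities from the proof of Theorem 5 are bounded in $\mathbb L$ uniformly in $n$. Testing with the same product functions as there shows that (3.3) holds under $Q$ for each $\xi_j$.

For all $j$ and $R$, we have

$$
E^{Q_n}\!\int_0^T\!|c_n-c_k|(t,X_t)\,dt\lesssim C_{\xi_j}\|(c_n-c_k)1_{|x|\le R}\|_{\mathbb L}+E^{Q_n}[1-\xi_j]+Q_n\Bigl(\sup_t|X_t|>R\Bigr).
$$

Thus the left-hand side tends to zero as $n,k\to\infty$. Likewise, $E^Q\int_0^T|c-c_k|(t,X_t)\,dt\to0$.

Let $\mathcal A_c$ denote the generator of the pair $(W,X)$ with coefficients $c$. Let $\phi\in C_c^\infty(\mathbb R^{m+d})$ and $s<t$. Let $\Theta$ be bounded, measurable with respect to the information up to time $s$, and continuous in the path of $X$. Then

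$$
E^{Q_n}\Bigl[\Theta\Bigl(\phi(W_t,X_t)-\phi(W_s,X_s)-\int_s^t\mathcal A_{c_n}\phi\,dr\Bigr)\Bigr]=0 .
$$

Replace $c_n$ by $c_k$, let $n\to\infty$, and then let $k\to\infty$. The preceding bounds control both replacement errors. The identity therefore holds for $Q$ and $c$, so $Q$ is the law of a solution. ∎

### 4.2 Triangular systems

We first add one coordinate at a time. The coefficients may then depend on the whole past of the earlier coordinates. Let $Z$ be the canonical process on $C([0,T];\mathbb R^n)$.

**Theorem 7.** *Let $A$ and $B$ be bounded predictable functionals of $Z$, with $A$ symmetric and $A\ge\nu\,\mathrm{Id}$. Fix an initial law and an integer $0\le n_0<n$. Suppose that:*

1. *the leading $n_0\times n_0$ block of $A$ depends only on the first $n_0$ coordinates, and its driftless martingale problem, with the induced initial law, has exactly one solution;*
2. *if $k:=\max(i,j)>n_0$, then $A_{ij}$ is a predictable function of $t$, of the paths of $Z^1,\dots,Z^{k-1}$, and of the current value $Z^k_t$.*

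*Then the martingale problem for $A:D^2+B\cdot\nabla$ has exactly one solution. In particular, taking $n_0=0$, weak existence and uniqueness hold for (1.1) from every initial law.*

*Proof.* By Girsanov's Theorem, we may assume that $B=0$. Let $k>n_0$, and suppose that the problem for $Y:=(Z^1,\dots,Z^{k-1})$ has a unique solution $P$. Write the leading $k\times k$ block of $A$ as

$$
\begin{pmatrix}A'&C^\top\\ C&a\end{pmatrix},\tag{4.3}
$$

where $A'$ is the diffusion matrix of $Y$.

Since $P$ is the only solution with its initial law, it is extremal among such solutions. By the Jacod–Yor Theorem [11, Theorem III.4.29], every martingale in the augmented filtration of $Y$ is the sum of its initial value and a stochastic integral with respect to $Y$. Therefore the path space of $Y$, with the Brownian motion

$$
W:=\int_0^\cdot(2A')^{-1/2}\,dY,
$$

is an environment. For $k=1$ we use the trivial environment. Define

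$$
\sigma:=2C\,(2A')^{-1/2}.\tag{4.4}
$$

By the second hypothesis, $a$ and $\sigma$ are predictable functions of $(\omega,t,x)$, where $x$ is the current value of the $k$-th coordinate. Moreover,

$$
2a-\sigma\sigma^\top=2\bigl(a-C(A')^{-1}C^\top\bigr)\ge2\nu\,\mathrm{Id},
$$

because a Schur complement inherits the lower bound of the full matrix. Thus (2.2) holds.

If $(Y,X)$ solves the martingale problem for (4.3), then $Y$ solves the problem for $A'$ in its own filtration, so it has law $P$. By Lévy's Theorem, $W$ is a Brownian motion in the joint filtration, and $d\langle X,W\rangle=\sigma\,dt$. Hence $X$ is a solution in the sense of section 2. Conversely, each solution in that sense gives a solution for (4.3), since $dY=(2A')^{1/2}dW$ in every extension.

The case $d=1$ of Theorem 6 now gives existence and uniqueness for the first $k$ coordinates. Induction on $k$ completes the proof. ∎

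For Markovian coefficients, larger blocks can also be added. Write $z=(z^0,z^1,\dots,z^r)$, with $z^k\in\mathbb R^{d_k}$, where the block $z^0$ may be absent. For $k\ge1$, put $y:=(z^0,\dots,z^{k-1})$ and $x:=z^k$. Define $a$ and $\sigma$ from the corresponding leading block of $A$ by (4.3) and (4.4).

**Theorem 8.** *Let $A(t,z)$ and $B(t,z)$ be bounded and Borel measurable, with $A$ symmetric and $A\ge\nu\,\mathrm{Id}$. Suppose that the $(j,k)$ block of $A$ depends only on $t,z^0,\dots,z^{\max(j,k)}$, and that the driftless martingale problem for $z^0$ is well-posed. Suppose also that each block $k\ge1$ satisfies one of the following:*

1. *$d_k=1$;*
2. *(2.3) holds with $d=d_k$ and a Borel function $\kappa(t,y)$ that is bounded above and away from zero;*
3. *$a$ and $\sigma$ are uniformly continuous in $x$, uniformly in $(t,y)$.*

*Then the martingale problem for $A:D^2+B\cdot\nabla$ is well-posed from every starting point.*

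*Proof.* We may again take $B=0$. We use two standard facts from [14, Chapter 2]. First, the space-time occupation measure of any solution is absolutely continuous. Second, let $A_\ell$ be mollifications of $A$. For any initial time and law, the corresponding solutions are tight, and every limit point solves the problem for $A$. In particular, solutions exist.

If the initial law is absolutely continuous, then so is the conditional law of each block given the earlier ones. The induction in the proof of Theorem 7, now using both cases of Theorem 6, gives uniqueness for every such initial law and every initial time.

We pass to point masses by a continuity argument in the spirit of [15]. Let $Z$ be a solution starting from $z_*$, say at time $0$, and let $\mu_s$ be the law of $Z_s$. Fix

$$
\Psi:=\prod_{i=1}^k\phi_i(Z_{t_i}),\qquad 0<t_1<\dots<t_k\le T,\quad\phi_i\in C_c(\mathbb R^n).
$$

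For $s<t_1$, let $v_\ell(s,z)$ be the expectation of $\Psi$ for the diffusion with matrix $A_\ell$ started at $(s,z)$. These functions are uniformly bounded and solve $\partial_sv_\ell+A_\ell:D^2v_\ell=0$. By the Krylov–Safonov Hölder estimate [20], a subsequence converges locally uniformly on $[0,t_1)\times\mathbb R^n$ to a bounded continuous function $v$. This function does not depend on the solution $Z$.

By the first fact, $\mu_s$ is absolutely continuous for almost every $s\in(0,t_1)$. For such $s$, the process $(Z_t)_{t\ge s}$ is the unique solution with initial law $\mu_s$. By the second fact,

$$
E\,\Psi=\lim_{\ell\to\infty}\int v_\ell(s,z)\,\mu_s(dz)=\int v(s,z)\,\mu_s(dz).
$$

Letting $s\to0$ gives $E\,\Psi=v(0,z_*)$, which determines the law of $Z$. ∎

For coefficients independent of time, the first two coordinates may be coupled arbitrarily, and a scalar factor may depend on all the variables.

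**Corollary 9.** *Let $n\ge2$ and $A(z)=\vartheta(z)\hat A(z)$, where $\vartheta$ is a Borel function bounded above and away from zero, and $\hat A$ is bounded, Borel measurable and uniformly positive definite. Suppose that $\hat A_{ij}$ depends only on $z_1,\dots,z_{\max(i,j,2)}$. Then the martingale problem is well-posed for every bounded measurable drift.*

*Proof.* Girsanov's Theorem removes the drift, and a time change [29, section 6.5] removes $\vartheta$. The problem for the first two coordinates is well-posed by Krylov's planar theorem [13]. If $n>2$, apply Theorem 7 with $n_0=2$ and arbitrary $T$. ∎

## 5 Sharpness

One might expect a block triangular system to be well-posed as soon as its diagonal blocks are. We deduce from Nadirashvili's example that this is false, even when the diagonal blocks are constant.

**Theorem 10.** *There is a Borel function $\sigma\colon\mathbb R^3\times\mathbb R^2\to\mathbb R^{2\times3}$ such that*

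$$
A=\frac12\begin{pmatrix}\mathrm{Id}_3&\sigma^\top\\ \sigma&\mathrm{Id}_2\end{pmatrix}
$$

*is uniformly positive definite, and its martingale problem has more than one solution starting from the origin. Consequently, the first case of Theorem 6 does not extend to $d=2$, and $\max(i,j)$ cannot be replaced by $\max(i,j)+1$ in (1.2).*

*Proof.* By [22, 27], there is a bounded, measurable, uniformly positive definite matrix function $c$ on $\mathbb R^3$ for which the martingale problem for $\frac12c:D^2$ is not well-posed. After a time change, a translation and a dilation, we may assume that $c_{11}=1$ and that two solutions starting from the origin have different laws on $[0,T]$. Write

$$
c=\begin{pmatrix}1&v^\top\\ v&e\end{pmatrix}.
$$

Multiplying the last two coordinates by $\theta>0$ multiplies $e-vv^\top$ by $\theta^2$ and $e^2$ by $\theta^4$. Taking $\theta$ small, we may therefore assume that $e-vv^\top-\frac14e^2$ is uniformly positive definite.

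For $(w,x)\in\mathbb R^3\times\mathbb R^2$, define

$$
z:=(w_1,\ x_1-w_2,\ x_2-w_3),\qquad\sigma(w,x):=\bigl(v(z),\ \mathrm{Id}_2-\tfrac12e(z)\bigr).
$$

Then $\mathrm{Id}_2-\sigma\sigma^\top=e-vv^\top-\frac14e^2$, so $A$ is uniformly positive definite. In the linear coordinates $(z,w')$, where $w':=(w_2,w_3)$, the covariance matrix $2A$ becomes

$$
\begin{pmatrix}c(z)&\ell(z)^\top\\ \ell(z)&\mathrm{Id}_2\end{pmatrix}
$$

for a bounded Borel function $\ell$. Given a solution $Z$ for $\frac12c:D^2$ and an independent Brownian motion $\widetilde W$, set $W'_0:=0$ and

$$
dW':=\ell c^{-1}\,dZ+(\mathrm{Id}_2-\ell c^{-1}\ell^\top)^{1/2}\,d\widetilde W .
$$

The pair $(Z,W')$ is a martingale with the required covariance. Different laws of $Z$ give different laws of $(W,X)$.

In each solution, $W$ is a three-dimensional Brownian motion, and $X$ is a solution in the environment generated by $W$, with $d=2$ and $a=\frac12\mathrm{Id}_2$. Finally, all entries of $A$ with $\max(i,j)\le3$ are constant. Hence $A_{ij}$ depends on at most the first $\max(i,j)+1$ coordinates. ∎

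When $a=\frac12\mathrm{Id}$, ellipticity means that the operator norm of $\sigma$ is uniformly less than one. If its Frobenius norm is uniformly less than one, then (C) holds for small $\kappa$, because

$$
(\operatorname{Tr}a+\kappa)^2-d\bigl(|a|^2+\kappa|\sigma|^2+\kappa^2\bigr)=d\kappa\,(1-|\sigma|^2)-(d-1)\kappa^2 .
$$

The two norms agree when $d=1$ or $m=1$.

The lower bound in (2.2) cannot be replaced by a lower bound on $a$ alone, even for $d=1$. Indeed, both $X=W$ and $X=2W$ solve $dX=(1+1_{\{X\ne W\}})\,dW$ with $X_0=0$.

## 6 Stochastic differential games

Let the data satisfy the hypotheses of Theorem 3. A *controlled process* consists of an extension, progressive controls $\alpha_t\in\Lambda_1$ and $\beta_t\in\Lambda_2$, and a process $X$ with initial law $\mu_0$ and characteristics $(a,\sigma,b)^{\alpha_t\beta_t}(t,X_t)$. Its cost is

$$
J:=\bar E\Bigl[\int_0^Tf^{\alpha_t\beta_t}(t,X_t)\,dt+g(X_T)\Bigr].
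$$

The first player minimises $J$, and the second maximises it. A *feedback* is a predictable function of $(\omega,t,x)$ with values in the relevant control set.

If $d\ge2$, we assume that $\mu_0$ has a density in $L^2(\Omega\times\mathbb R^d)$, that $g$ is continuous in $x$, and that $E\sup_x|g|<\infty$. If $d=1$, the initial law is arbitrary, and these properties of $g$ are automatic. We also assume the Isaacs condition: the operations $\min_\alpha$ and $\max_\beta$ commute on

$$
a^{\alpha\beta}:M+\sigma^{\alpha\beta}:M'+b^{\alpha\beta}\cdot p+f^{\alpha\beta}
$$

for all $(\omega,t,x,M,M',p)$.

**Theorem 11.** *Under these assumptions, every pair of feedbacks determines a controlled process that is unique in law. Let $u$ solve (2.8), and set $V:=E\int u(0,x)\,\mu_0(dx)$. There are feedbacks $\alpha^*$ and $\beta^*$ such that every controlled process satisfies*

$$
J\le V\quad\text{if }\alpha_t=\alpha^*(t,X_t),\qquad J\ge V\quad\text{if }\beta_t=\beta^*(t,X_t).
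$$

*In particular, the game has value $V$, and $(\alpha^*,\beta^*)$ is a saddle point.*

*Proof.* Inserting feedbacks into the coefficients produces a predictable triple with values in $\mathcal C$. The first assertion therefore follows from Theorem 6.

Set $H^{\alpha\beta}:=\dot u+L^{\alpha\beta}u+f^{\alpha\beta}$. The weight $\xi=1$ is admissible, and Theorem 5 applies to every controlled process. We may thus take expectations in (3.1) and let $\delta\to0$, which gives

$$
J=V+\bar E\int_0^TH^{\alpha_t\beta_t}(t,X_t)\,dt.\tag{6.1}
$$

By measurable selection, there is a feedback $\alpha^*$ that minimises $\max_\beta H^{\alpha\beta}$, and a feedback $\beta^*$ that maximises $\min_\alpha H^{\alpha\beta}$. The equation (2.8) and the Isaacs condition imply that, outside a predictable null set,

$$
H^{\alpha^*\beta}\le0\le H^{\alpha\beta^*}\qquad\text{for all }\alpha,\ \beta .
$$

By (3.3), controlled processes almost surely spend no time in this null set. The result follows from (6.1). ∎

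## 7 Conclusion

The Cordes renormalisation extends to backward stochastic equations, and in one space dimension it requires only ellipticity. This gives uniqueness in law for all uniformly elliptic diffusions with bounded measurable triangular coefficients. One further coordinate of dependence can destroy uniqueness.

Two questions are not answered here. For blocks of dimension at least two in a non-Markovian environment, we have treated only absolutely continuous initial laws. We also do not know whether uniqueness persists when the entries in (1.2) are allowed to depend continuously on the later coordinates.
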